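\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\SA}{{\mathcal A}}
\newcommand{\SL}{{\mathcal L}}
\newcommand{\SO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ML}{\operatorname{ML}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{claim}{\sc Claim}

\begin{document}
\title{Deformations of affine spaces}
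\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A logarithmic deformation of the affine plane is again the affine plane, and $\A^1$-fibrations on smooth affine
surfaces persist under logarithmic deformations. We ask whether this holds in higher dimension.
Theorem \ref{main} gives, for every $N\ge 6$, a logarithmic deformation in which a dense set of fibers is isomorphic
to $\A^N$, while the very general fiber has no $\A^1$-fibration, no $G_a$-action and no cylinder. The fibers are
built from quadric surface bundles over the plane, and the two alternatives correspond to the existence and the
absence of a rational section. We also show that the existence of a $G_a$-action is not deformation invariant in
dimension three, and that the existence of a cylinder is not deformation invariant in dimension four.
\end{abstract}

\maketitle

\section*{Introduction}

Every smooth affine variety degenerates to its tangent space at a point. To obtain a useful deformation theory of
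affine varieties, one therefore deforms a smooth completion together with its normal crossing boundary. These are
the logarithmic deformations of Kawamata \cite{Kawamata}. Gurjar, Masuda and Miyanishi \cite{GMM} showed that they
respect the structure theory of affine surfaces. The existence of an $\A^1$-fibration and the existence of a
$G_a$-action pass from one fiber to all fibers \cite[Lemma 2.2]{GMM}, and so does the triviality of the
Makar-Limanov invariant \cite[Theorem 4.5]{GMM}. If one fiber is $\A^2$, then every fiber is $\A^2$
\cite[Lemma 4.2 and Theorem 4.6]{GMM}.

Another result of \cite{GMM} assembles fiberwise $\A^1$-fibrations into a global one after a base change.
Dubouloz and Kishimoto \cite{DK2} extended it to cylinders in all dimensions. Their theorem assumes that the general
fiber contains a cylinder, so it leaves open whether a cylinder in one fiber propagates. The argument for surfaces
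is not available, because negative logarithmic Kodaira dimension no longer implies the existence of a cylinder
\cite{DK1}. The basic case is the affine space itself. Is a small logarithmic deformation of $\A^N$ isomorphic to
$\A^N$? Does it retain at least one of the $\A^1$-fibrations of $\A^N$?

We answer both questions negatively for all $N\ge 6$ (Theorem \ref{main}). In our family each fiber either is $\A^N$
or contains no cylinder at all, and both kinds of fibers are dense. Hence no invariant of logarithmic deformations
can characterize $\A^N$, or even guarantee a single $G_a$-action on a variety having the invariants of $\A^N$.
Moreover, being isomorphic to $\A^N$ is not a constructible condition (Corollary \ref{cor}). Families of exotic
affine spaces close to $\A^N$ have recently come out of the cancellation problem \cite{OAI, ADWW}. Those varieties
carry many $G_a$-actions, and their relation to $\A^N$ is a stable isomorphism. Our construction does not use them.

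The model for Theorem \ref{main}, and an essential input, is the theorem of Hassett, Pirutka and Tschinkel \cite{HPT}
that rationality is not deformation invariant. It supplies a family of quadratic forms $q$ of rank four over
$\C[x_1,x_2]$ in which the isotropic members are dense and the very general member is anisotropic. We recall it in
Section 1. In Section 2 we cut $\A^N$ along a hypersurface on which $q$ acquires an isotropic vector, and we glue it
back by a nonlinear transformation preserving $q$. In Section 3 we show that the regluing can be undone if $q$ is
isotropic. The contrast between isotropic and anisotropic patching is familiar from quadratic bundles on affine
spaces \cite{Parimala}, and the substitution which we use is of the kind occurring in Freudenburg's derivations of
rank three \cite{Fr1}. In Section 4 we show that the regluing destroys all $G_a$-actions if $q$ is anisotropic.
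Here we follow Makar-Limanov's method of passing to an associated graded ring \cite{ML}.

Section 5 treats smaller dimensions by simpler constructions. We deform a threefold with trivial Makar-Limanov
invariant to threefolds without $G_a$-actions (Theorem \ref{three}), and a fourfold with a cylinder to fourfolds
without cylinders (Theorem \ref{four}). We do not decide whether $\A^3$, $\A^4$ and $\A^5$ have nontrivial
logarithmic deformations.

\section{Logarithmic deformations of the affine space}

The ground field is $\C$. Let $T$ be a smooth irreducible variety. A smooth affine morphism $f:Y\to T$ with
irreducible fibers is called a {\em log deformation} if it extends to a smooth projective morphism $\ol Y\to T$ such
that $\ol Y\setminus Y$ is a divisor with simple normal crossings all of whose strata are smooth over $T$. By
resolution of singularities and generic smoothness, every smooth affine morphism with irreducible fibers becomes a
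log deformation over a dense open subset of $T$. A property holds for {\em very general} $t$ if it holds outside a
countable union of proper closed subsets.

A {\em cylinder} in a variety $X$ is a nonempty open subset of the form $Z\times\A^1$. An {\em $\A^1$-fibration} is
a dominant morphism from $X$ whose general fibers are affine lines. All $G_a$-actions are understood to be nontrivial.
An affine variety with an $\A^1$-fibration or a $G_a$-action contains a cylinder \cite{KM, Fr2}. The Makar-Limanov
invariant $\ML(X)$ is the intersection of the kernels of all locally nilpotent derivations of $\SO(X)$. We refer to
\cite{Fr2} for the elementary properties of these derivations.

\begin{thm}\label{main}
Let $N\ge 6$. There exist a log deformation $Y\to\Lambda$ of relative dimension $N$ and a subset
$\Sigma\subset\Lambda$ with the following properties.
\begin{enumerate}
\item[(1)] $\Sigma$ is a countable union of proper closed subsets, and it is dense in the Euclidean topology.
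\item[(2)] If $t\in\Sigma$, then $Y_t\cong\A^N$.
\item[(3)] If $t\notin\Sigma$, then $Y_t$ contains no cylinder. In particular, $Y_t$ has neither an
$\A^1$-fibration nor a $G_a$-action.
\end{enumerate}
There is also a log deformation over a smooth rational curve in which one fiber is $\A^N$ and all but countably many
fibers contain no cylinder.
\end{thm}

The proof is completed in Section 4. We begin with the parameter space. Let $\Lambda_0$ be the vector space of
quadratic forms
\[
q=\sum_{1\le i\le j\le4}q_{ij}(x_1,x_2)\,v_iv_j,\qquad q_{ij}\in\C[x_1,x_2],\quad \deg q_{ij}\le 2 .
\]
We write $q_t$ for the form given by $t\in\Lambda_0$. Let $\Sigma_0$ be the set of $t$ such that $q_t$ is isotropic
over $K=\C(x_1,x_2)$.

\begin{lem}\label{HPT}
$\Sigma_0$ is a countable union of proper closed subsets of $\Lambda_0$, and it is dense in the Euclidean topology.
\end{lem}

\begin{proof}
The form $q_t$ defines a hypersurface of bidegree $(2,2)$ in $\BP^2\times\BP^3$, and $t\in\Sigma_0$ means that its
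projection to $\BP^2$ has a rational section. Hassett, Pirutka and Tschinkel prove that the hypersurfaces with a
rational section are dense in the Euclidean topology, and that the very general hypersurface is not stably rational
\cite[Sections 3--5]{HPT}. A rational section makes a smooth member rational, so $\Sigma_0\ne\Lambda_0$. Finally,
for each $n$, the existence of a nonzero isotropic vector with polynomial entries of degree at most $n$ is a closed
condition on $t$.
\end{proof}

Put $\la v,w\ra=q(v+w)-q(v)-q(w)$, and let $d$ be the determinant of this bilinear form. Write
\[
q(v_1,v_2,0,0)=\alpha v_1^2+2\beta v_1v_2+\gamma v_2^2,\qquad a=\beta^2-\alpha\gamma .
\]
We choose a dense affine open set $\Lambda\subset\Lambda_0$ on which the following conditions hold.
\begin{enumerate}
\item[(i)] The polynomial $d$ defines a smooth curve of degree $8$ in $\BP^2$.
\item[(ii)] The polynomials $\alpha,\beta,\gamma$ have no common zero.
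\item[(iii)] At no point of $\A^2$ does the radical of $q$ contain a nonzero vector $(v_1,v_2,0,0)$.
\end{enumerate}
A general form satisfies (i) by Bertini's theorem, because the symmetric matrices of corank at least two have
codimension three. It satisfies (ii) and (iii) by counting dimensions. By (i), the form $q$ has rank at least three
at every point, and $d$ is not a square. We put $\Sigma=\Sigma_0\cap\Lambda$. Lemma \ref{HPT} allows us to shrink
$\Lambda$ whenever necessary.

\section{Construction of twisted $\A^4$-bundles}

A {\em hyperbolic pair} for a quadratic form $q$ over a ring is a pair of vectors $f_1,f_2$ with $q(f_1)=q(f_2)=0$
and $\la f_1,f_2\ra=1$. An isotropic vector $f_1$ belongs to such a pair as soon as the linear form $\la f_1,\cdot\ra$
is surjective. If $q(e)=\la e,w\ra=0$, the Eichler transformation
\[
E(e,w):\ v\longmapsto v+\la v,e\ra w-\la v,w\ra e-q(w)\la v,e\ra e
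\]
preserves $q$ and $\la\cdot,e\ra$. Its inverse is $E(e,-w)$, and it is unchanged if a multiple of $e$ is added to $w$.

Let $\Gamma=\SO(\Lambda)$, and let $q$ now denote the universal form over $\Gamma[x_1,x_2]$. Put
\[
B=\Gamma[x_1,x_2,y],\qquad \delta_0=y^2-a .
\]
The element $a$ is not a square, since some $q_t$ is anisotropic. So $B/(\delta_0)$ is a domain. Over this ring
the matrix
\[
\begin{pmatrix}\alpha&\beta-y\\ \beta+y&\gamma\end{pmatrix}
\]
has determinant zero, and its entries generate the unit ideal by (ii). Its kernel, placed in the first two
coordinates, is therefore a direct summand of rank one of $(B/(\delta_0))^4$. This summand is isotropic and contains
$(y-\beta,\alpha,0,0)$. By (iii), it gives a section of the quadric bundle $\{q=0\}$ which lies in the smooth locus
of the projection. By the infinitesimal lifting property, it lifts to an isotropic direct summand
\[
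\SL\subset (B/(\delta_0^8))^4
\]
of rank one. The pairing with $\SL$ vanishes nowhere, so $\SL^\perp$ is a direct summand of rank three.

We choose $e,u\in B^4$ whose classes lie in $\SL$ and $\SL^\perp$ respectively, such that
\[
e\equiv(y-\beta,\alpha,0,0),\qquad q(u)\not\equiv0\pmod{\delta_0}.
\]
The second condition can be met because a nondegenerate form of rank four does not vanish on a subspace of dimension
three. Let $h_0\in\Gamma[x_1,x_2]$ be the norm of the class of $q(u)$ in $B/(\delta_0)$, and put
\[
h=\alpha\, a\, d\, h_0\ne0 .
\]
We shrink $\Lambda$ so that $h$ specializes to a nonzero polynomial at every $t\in\Lambda$. Let $\nu$ be the degree
of $h$ in $x_1,x_2$.

Now put $m=N-4\ge2$ and $k=m+1+3(\nu+4)$. Define
\begin{gather*}
R=\Gamma[x_1,\dots,x_m],\qquad S=R[\tau],\\
P=\tau^k+x_1^k+\dots+x_m^k,\qquad \delta=P^2-a .
\end{gather*}
Note that $\delta$ is monic in $\tau$. We regard $S$ as a $B$-algebra by $y\mapsto P$, so that $e,u\in S^4$.
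We regard the polynomial ring $R[v]=R[v_1,\dots,v_4]$ as an $S$-algebra by $\tau\mapsto q(v)$. Thus
$R[v]=S[v]/(q(v)-\tau)$. With $\xi=\la v,e\ra$, consider the vector
\begin{equation}\label{theta}
\Theta=\Theta_{e,u}=v+\frac{\xi}{\delta}\bigl(\xi u-\la v,u\ra e\bigr)-\frac{\xi^3}{\delta^2}\,q(u)\,e .
\end{equation}
This is the formula for $E(e,\xi u/\delta)v$, although $q(e)$ and $\la e,u\ra$ vanish only modulo $\delta^8$.
Our family is $Y=\Spec A$, where
\[
A=S[\delta^2v_1,\dots,\delta^2v_4,\ \Theta_1,\dots,\Theta_4]\subset R[v][\delta^{-1}].
\]
Clearly $A[\delta^{-1}]=R[v][\delta^{-1}]$. For $t\in\Lambda$, we define $A_t\subset\C[x,v][\delta^{-1}]$ by
specializing all the data at $t$. The next lemma and its proof apply equally to $A_t$, with $\Gamma$ replaced by $\C$.

\begin{lem}\label{local}
Let $O$ be a local domain which is flat over $R$, and assume that $q$ has a hyperbolic pair over $O$. Then there
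exist $e',u'\in O[\tau]^4$ such that
\[
q(e')=\la e',u'\ra=0,\qquad e'\equiv e,\quad u'\equiv u\pmod{\delta^8}.
\]
The substitution $v\mapsto\Theta'=\Theta_{e',u'}$ is an $O[\tau]$-automorphism of $O[v][\delta^{-1}]$, and it maps
$O[v]$ onto $A\otimes_RO$.
\end{lem}

\begin{proof}
Let $f_1,f_2$ be a hyperbolic pair and let $M$ be its orthogonal complement. Then $M$ is free of rank two, and
$q|_M$ is nonzero modulo the maximal ideal of $O$. The ring $\ol S=O[\tau]/(\delta^8)$ is finite over $O$, hence
semilocal. So $\SL\otimes\ol S$ has a generator
\[
\varepsilon=\lambda f_1+\mu f_2+z,\qquad z\in M\otimes\ol S .
\]
For $w\in M$, the coefficient of $f_1$ in $E(f_1,w)\varepsilon$ is $\lambda-\la z,w\ra-\mu q(w)$. Modulo each maximal
ideal of $\ol S$ this is a nonzero polynomial in $w$. Indeed, otherwise $\lambda$, $\mu$ and $\la z,\cdot\ra$ would
vanish there, and so would $\la\varepsilon,\cdot\ra$. Hence this coefficient is a unit if $w$ is a general
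$\C$-linear combination of a basis of $M$. Being isotropic, $E(f_1,w)\varepsilon$ is then a unit multiple of a vector
\[
f_1+z_1-q(z_1)f_2=E(f_2,z_1)f_1,\qquad z_1\in M\otimes\ol S .
\]
Lift $z_1$ to $M\otimes O[\tau]$ and put $g=E(f_1,-w)E(f_2,z_1)$. This is an isometry of $O[\tau]^4$, and $gf_1$
generates $\SL\otimes\ol S$. Choose $c\in O[\tau]$ with $e\equiv c\,gf_1\pmod{\delta^8}$. Then
\[
e'=c\,gf_1,\qquad u'=u-\la u,gf_1\ra\,gf_2
\]
have the required properties.

We have $\Theta'=E(e',\la v,e'\ra u'/\delta)v$. Thus the substitution $v\mapsto\Theta'$ over $O[\tau][\delta^{-1}]$
preserves $q(v)$ and $\la v,e'\ra$, and its inverse is $v\mapsto\Theta_{e',-u'}$. Dividing by $q(v)-\tau$, we obtain
the asserted automorphism. The formula for the inverse shows that $\delta^2v_i\in O[\tau][\Theta']$.

By (\ref{theta}), each $\Theta_i-\Theta'_i$ is $\delta^6$ times a polynomial of degree at most three in $v$ over
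$O[\tau]$. Hence it lies in $O[\tau][\delta^2v]$. Since $O$ is flat and $\tau=q(\Theta')$, we conclude that
\[
A\otimes_RO=O[\tau][\delta^2v,\Theta]=O[\tau][\delta^2v,\Theta']=O[\tau][\Theta']=O[\Theta'].\qedhere
\]
\end{proof}

\begin{lem}\label{smooth}
The morphism $Y\to\Spec R=\Lambda\times\A^m$ is smooth, and its geometric fibers are isomorphic to $\A^4$. For every
$t\in\Lambda$ we have $Y_t=\Spec A_t$, and $A_t$ is factorial.
\end{lem}

\begin{proof}
Let $O$ be the strict henselization of $R$ at a prime ideal. The form $q$ has a nondegenerate binary subform over
$O$, hence a hyperbolic pair. By Lemma \ref{local}, $A\otimes_RO\cong O[v]$ as $O[\tau]$-algebras. The first
assertion follows by faithfully flat descent. The same isomorphisms show that $\delta$ is not a zero divisor in
$\SO(Y_t)$. The natural surjection $\SO(Y_t)\to A_t$ becomes bijective after inverting $\delta$, so it is bijective.

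They also show that $A_t$ is flat over $\C[x,\tau]$ with geometrically integral fibers. Indeed, this is true of
$\C[x,v]$, because $q$ has rank at least three everywhere. Hence the prime factors of $\delta$ in $\C[x,\tau]$
remain prime in $A_t$. Since $A_t[\delta^{-1}]$ is factorial, so is $A_t$ by Nagata's criterion.
\end{proof}

\section{Triviality in the isotropic case}

In Sections 3 and 4 we fix $t\in\Lambda$ and omit it from the notation for rings and forms. Thus
$R=\C[x_1,\dots,x_m]$, $S=R[\tau]$ and $A=A_t$.

\begin{thm}\label{iso}
If $t\in\Sigma$, then $A$ is a polynomial ring in four variables over $R$. In particular, $Y_t\cong\A^N$.
\end{thm}

To apply Lemma \ref{local}, we need a hyperbolic pair at every point, including the points where $q$ degenerates.
The following lemma belongs to the theory of quadric surface bundles with simple degeneration \cite{APS}. We give
a direct proof.

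\begin{lem}\label{pair}
Let $t\in\Sigma$ and let $(O,\gm)$ be the local ring of a closed point of $\Spec\C[x_1,x_2]$. Then $q$ has a
hyperbolic pair over $O$.
\end{lem}

\begin{proof}
We can diagonalize $q$ over $O$ so that three of its coefficients are units. After multiplication by a unit, $q$
takes the form
\[
(j,w)\longmapsto j^2-d'w^2 .
\]
Here $j$ runs through the pure quaternions of an Azumaya quaternion algebra $\SA$ over $O$, $w\in O$, and $d'$ equals
$d$ up to the square of a unit. By (i), $d'$ is not a square in $K$ and $d'\notin\gm^2$. Therefore
$O'=O[\sqrt{d'}]$ is a regular domain.

If $(j,w)$ is a nonzero isotropic vector over $K$, then $j-w\sqrt{d'}$ is a nonzero element of reduced norm zero.
So $\SA$ splits over the fraction field of $O'$. The Brauer group of a regular domain injects into that of its
fraction field \cite{AG}. Hence $\SA\otimes_OO'\cong\operatorname{End}_{O'}(M)$ for a projective $O'$-module $M$ of
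rank two.

The left $\SA$-module $M$ is free of rank four over $O$. As $\SA/\gm\SA$ is the algebra of $2\times2$ complex
matrices, $M/\gm M\cong\SA/\gm\SA$. By Nakayama's lemma, $M\cong\SA$. The endomorphism $\sqrt{d'}$ of $M$ is then
right multiplication by an element $j_0\in\SA$ with $j_0^2=d'$. This element is not central, since $d'$ is not a
square. As its square is central, it is a pure quaternion. Moreover $j_0\notin\gm\SA$, since $d'\notin\gm^2$.
Thus $(j_0,1)$ is isotropic and pairing with it is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
By Lemmas \ref{pair} and \ref{local}, $A\otimes_RR_\gm$ is a polynomial ring in four variables over $R_\gm$ for every
maximal ideal $\gm$ of $R$. By the theorem of Bass, Connell and Wright \cite{BCW}, a finitely presented algebra with
this property is the symmetric algebra of a projective module of rank four. This module is free by the
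Quillen--Suslin theorem.
\end{proof}

\section{Absence of $\A^1$-fibrations in the anisotropic case}

\begin{thm}\label{aniso}
If $t\notin\Sigma$, then $A$ has no nonzero locally nilpotent derivation, and $Y_t$ contains no cylinder.
\end{thm}

We filter $A$ by the degree in $v$. The regluing produces multiple fibers of the associated graded ring over the
hypersurface $\delta=0$. These force a homogeneous locally nilpotent derivation to annihilate $S$, and the anisotropy
of $q$ excludes the remaining derivations. We first recall two standard facts (cf.\ \cite{ML} and \cite{KPZ}).

\begin{lem}\label{standard}
\begin{enumerate}
\item[(1)] Let $A$ be an affine domain, and let $\deg$ be the order of pole along a prime divisor on a normal model
of its fraction field. If $A$ has a nonzero locally nilpotent derivation, then the associated graded ring $\gr A$
has a nonzero homogeneous one.
\item[(2)] Let $G=\bigoplus_{n\ge0}G_n$ be a graded domain of transcendence degree at least two over a field
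$G_0\supset\C$. If $G$ has a nonzero homogeneous locally nilpotent derivation, then there is a homogeneous element
$f\ne0$ of positive degree such that the degree zero part $G_{(f)}$ of $G[f^{-1}]$ is a polynomial ring in one variable
over a $G_0$-subalgebra.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $D$ be the derivation. The valuation ring is a localization of an affine domain, so it is stable under a
nonzero multiple of $D$. Hence $\deg Df-\deg f$ is bounded above. Let $c$ be its maximum for $0\ne f\in A$. Then $D$
induces a nonzero derivation of degree $c$ on $\gr A$, which is again locally nilpotent.

(2) The kernel $H$ of the derivation $D$ is a graded $G_0$-algebra of positive transcendence degree. Let $n>0$ be the
greatest common divisor of its degrees. Choose a homogeneous $r$ with $Dr\ne0$ and $D^2r=0$. Choose a nonzero
homogeneous multiple $f\in H$ of $Dr$, of positive degree, such that $H[f^{-1}]$ has a homogeneous unit $g$ of degree $n$.
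Then $G[f^{-1}]=H[f^{-1}][r]$. If $j$ is the least positive integer with $n\mid j\deg r$, then
$G_{(f)}=H_{(f)}[r^jg^{-j(\deg r)/n}]$.
\end{proof}

Assume from now on that $t\notin\Sigma$. Let $F=\C(x_1,\dots,x_m,\tau)$ be the fraction field of $S$. It is purely
transcendental over $K$, so $q$ is anisotropic over $F$, and neither $a$ nor $d$ is a square in $F$. We have
\[
A\subset A_F=A\otimes_SF=F[v]/(q(v)-\tau).
\]
Let $\deg$ be the degree in $v$ on $A_F$. It is the order of pole along the quadric at infinity, and
$\gr A_F=F[v]/(q)$. Put $G=\gr A$. This is a graded $S$-subalgebra of $F[v]/(q)$ with $G\otimes_SF=F[v]/(q)$.
Its transcendence degree over $\C$ is $m+4$. We do not need to know whether it is finitely generated.

\begin{lem}\label{mult}
Let $\gp$ be a prime ideal of $G$ such that $G_\gp$ is a discrete valuation ring whose residue field has
transcendence degree $m+3$ over $\C$. If $\delta\in\gp$ and $h\notin\gp$, then $\ord_\gp\delta$ is divisible by three.
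\end{lem}

\begin{proof}
The domain $R'=R[h^{-1}][\sqrt a]$ is finite and \'etale over $R[h^{-1}]$. Let $V$ be the localization of
$G_\gp\otimes_RR'$ at a maximal ideal. It is a discrete valuation ring unramified over $G_\gp$, with finite residue
field extension. Let $O$ and $S'$ be the localizations of $R'$ and $R'[\tau]$ at the centers of $V$. Then $S'$ is a
regular local ring, flat over $S$, with fraction field $F'=F\otimes_SS'=F(\sqrt a)$. Put
$A'=A\otimes_SS'\subset A_{F'}$. By flatness $\gr A'=G\otimes_SS'$, and $V$ is a localization of this ring.

The binary form $q(v_1,v_2,0,0)$ is hyperbolic over $O$. So Lemma \ref{local} gives $A'=S'[\Theta_{e',u'}]$.
In $S'$ the element $h$ is a unit and $\delta$ is not. By the definition of $h$, the form $q$ is nondegenerate over
$S'$, the vector $e'$ is unimodular, and $\rho=q(u')$ is a unit. Complete $e'$ to a hyperbolic pair $e',f'$. Adding
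a multiple of $e'$ to $u'$ changes neither $\rho$ nor $\Theta_{e',u'}$, so we may assume $\la u',f'\ra=0$. Let $u''$
generate the orthogonal complement of $e',f',u'$, and write
\[
v=\eta e'+\xi f'+zu'+wu'',\qquad q(v)=\xi\eta+\rho z^2+\sigma w^2 .
\]
Then (\ref{theta}) gives $A'=S'[\xi,\eta_1,z_1,w]$, where
\[
z_1=z+\frac{\xi^2}{\delta},\qquad \eta_1=\eta-\frac{2\rho\xi z}{\delta}-\frac{\rho\xi^3}{\delta^2}.
\]
Put $\eta_2=\delta^2\eta$ and $C=S'[\eta_1,\eta_2,w]\subset A'$.

\begin{claim}\label{c1}
$A'$ is a finite $C$-module.
\end{claim}

Indeed, we have the relations
\[
\rho z_1^2=\tau-\xi\eta_1-\sigma w^2,\qquad \rho\xi^3=2\rho\delta\,\xi z_1+\delta^2\eta_1-\eta_2 .
\]
Give $\xi$ weight $2$, $z_1$ weight $3$, and the coefficients in $C$ weight $0$. The relations express $z_1^2$ and
$\xi^3$ by terms of smaller weight. Hence the elements $\xi^iz_1^j$ with $i\le2$ and $j\le1$ generate $A'$ over $C$.

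The leading forms of $\eta_1,\eta_2,w$ are $\theta=-\rho\xi^3/\delta^2$, $\delta^2\eta$ and $w$.

\begin{claim}\label{c2}
$\gr A'$ is integral over $S'[\theta,\delta^2\eta,w]$.
\end{claim}

The ring $F'[v]/(q)$ is free over the polynomial ring $F'[\xi^3,\eta,w]$, with basis $\xi^iz^j$ for $i\le2$, $j\le1$.
Consequently $C$ is a polynomial ring over $S'$, hence normal, and $\gr C=S'[\theta,\delta^2\eta,w]$. It also
follows that $A_{F'}$ is free over $C\otimes_{S'}F'$ with the same basis, and that
\[
\deg\Bigl(\sum c_{ij}\xi^iz^j\Bigr)=\max(\deg c_{ij}+i+j)\qquad(c_{ij}\in C\otimes_{S'}F').
\]
Let $f\in A'$ have degree $n$, and let $X^6+c_1X^5+\dots+c_6$ be the characteristic polynomial of multiplication
by $f$ on this free module. The last formula gives $\deg c_l\le ln$. By Claim \ref{c1} and the normality of $C$,
all $c_l$ lie in $C$. The part of degree $6n$ of the equation $f^6+c_1f^5+\dots+c_6=0$ is thus an integral equation
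for the leading form of $f$ over $\gr C$. This proves Claim \ref{c2}.

The residue field of $V$ is therefore algebraic over the subfield generated by the images of $S'$, $\theta$,
$\delta^2\eta$ and $w$. The image of $S'$ has transcendence degree at most $m$, because $\delta$ maps to zero.
Since the residue field has transcendence degree $m+3$, the image of $\theta$ is transcendental. In particular,
$\theta$ is a unit of $V$. Now $\delta^2\theta=-\rho\xi^3$ gives $2\ord_V\delta=3\ord_V\xi$.
\end{proof}

\begin{lem}\label{vertical}
Every locally nilpotent derivation $D$ of $G$ annihilates $S$.
\end{lem}

\begin{proof}
We may assume $D\ne0$. Let $\Omega$ be the fraction field of $\Ker D$, which has transcendence degree $m+3$.
Inverting the nonzero elements of $\Ker D$ turns $G$ into a polynomial ring $\Omega[s]$. The local rings of
$\Omega[s]$ at its maximal ideals are thus rings $G_\gp$ as in Lemma \ref{mult}. Hence every root of the polynomial
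$\delta\in\Omega[s]$ either is a root of $h$ or has multiplicity at least three.

Write $x_0=\tau$, and let $\mu=\deg_sx_j$ be the largest of the degrees in $s$ of $x_0,\dots,x_m$. We must show
$\mu=0$. Suppose $\mu>0$ and put $p=\deg_sP$.

We first bound $p$ from below. Let a basis of the $\C$-derivations of $\Omega$ act on the coefficients of $\Omega[s]$,
and adjoin $d/ds$. We obtain a basis $\partial_1,\dots,\partial_{m+4}$ of the derivations of $\Omega(s)$, whose members
preserve $\Omega[s]$ and do not raise degrees. As $x_0,\dots,x_m$ are algebraically independent over $\C$, the matrix
$(\partial_lx_i)$ has a nonzero minor $J$ of size $m+1$. Replacing $x_j$ by $P=\sum x_i^k$ in this minor gives
$kx_j^{k-1}J$. Comparing degrees, we find $(k-1)\mu\le p+m\mu$, that is,
\begin{equation}\label{lower}
p\ge(k-m-1)\mu=3(\nu+4)\mu .
\end{equation}

Next we use the Mason--Stothers theorem \cite{Mason}. It says that if three coprime polynomials over a field of
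characteristic zero have sum zero and are not all constant, then each has degree less than the number of distinct
roots of their product. We apply it to $P^2-a-\delta=0$, after dividing by the greatest common divisor of $P^2$ and $a$.
We have $\deg_sa\le4\mu$, so $\deg_s\delta=2p$ by (\ref{lower}). The nonzero polynomial $h$ has at most $\nu\mu$
roots, and these include the roots of $a$. The polynomial $\delta$ has at most $2p/3$ other distinct roots. Therefore
\[
2p-4\mu<p+\frac{2p}{3}+\nu\mu .
\]
This says that $p<3(\nu+4)\mu$, contrary to (\ref{lower}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{aniso}]
Suppose that $A$ has a nonzero locally nilpotent derivation. By Lemmas \ref{standard}(1) and \ref{vertical},
$G\otimes_SF=F[v]/(q)$ has a nonzero homogeneous one. Let $Q\subset\BP^3_F$ be the quadric $q=0$.
By Lemma \ref{standard}(2), $Q$ is birational over $F$ to $Z\times\BP^1$, where $Z$ is a smooth projective curve.
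Since $Q$ is geometrically rational, $Z$ is a conic.

As $d$ is not a square in $F$, the Galois group of $F$ exchanges the two rulings of $Q_{\ol F}$. So the invariant part
of $\Pic Q_{\ol F}$ is generated by the hyperplane class. The exact sequence
\[
\Pic Q\to(\Pic Q_{\ol F})^{{\rm Gal}(\ol F/F)}\to\Br F\to\Br F(Q)
\]
now shows that its last map is injective. The Brauer class of $Z$ vanishes over $F(Z)\subset F(Q)$, hence over $F$.
Thus $Z\cong\BP^1_F$ and $Q$ is rational over the infinite field $F$. Then $Q$ has an $F$-point, which contradicts
the anisotropy of $q$.

Finally, suppose that $Y_t$ contains a cylinder $U\times\A^1$. We may take $U$ affine. The complement of the cylinder
is then a divisor, and it is principal by Lemma \ref{smooth}. So $A[f^{-1}]=\SO(U)[s]$ for some $f\in A$.
Being a unit of this ring, $f$ lies in $\SO(U)$. For large $n$, $f^n\partial/\partial s$ is a nonzero locally nilpotent
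derivation of $A$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{smooth}, $Y\to\Lambda$ is smooth and affine with irreducible fibers of dimension $N$. After shrinking
$\Lambda$, it is a log deformation. The assertions (1), (2) and (3) are Lemma \ref{HPT}, Theorem \ref{iso} and
Theorem \ref{aniso}. For the last assertion, restrict the family to the line joining a point of $\Sigma$ to a point
of $\Lambda\setminus\Sigma$. By (1), this line meets $\Sigma$ in a countable set.
\end{proof}

The density of $\Sigma$ is essential in this proof. It ensures that some fibers $\A^N$ survive the shrinking
of $\Lambda$, so that we never have to construct the completion explicitly.

\begin{cor}\label{cor}
In the family of Theorem \ref{main}, every fiber is rational, factorial and diffeomorphic to $\R^{2N}$. The following
conditions on $t$ are equivalent, and they define a subset of $\Lambda$ which is not constructible.
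\begin{enumerate}
\item[(1)] $Y_t\cong\A^N$.
\item[(2)] $\ML(Y_t)=\C$.
\item[(3)] $Y_t$ has a $G_a$-action.
\item[(4)] $Y_t$ has an $\A^1$-fibration.
\item[(5)] $Y_t$ contains a cylinder.
\end{enumerate}
\end{cor}

\begin{proof}
The fibers are rational by construction and factorial by Lemma \ref{smooth}. The fibers of a log deformation are
diffeomorphic by Ehresmann's theorem for pairs (cf.\ \cite[Section 3]{GMM}). Each condition is equivalent to
$t\in\Sigma$. A dense constructible set contains a nonempty Zariski open set, and $\Sigma$ does not.
\end{proof}

\section{Deformations in dimensions three and four}

We first show that the stability of $G_a$-actions and of the triviality of the Makar-Limanov invariant, proved for
surfaces in \cite{GMM}, fails in the next dimension.

\begin{thm}\label{three}
There is a log deformation of affine threefolds over a smooth rational curve such that one fiber has trivial
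Makar-Limanov invariant and all but countably many fibers have no $G_a$-action.
\end{thm}

We need a bound on multiplicities. Its proof uses the familiar device of moving one of the points (cf.\ \cite{Xu}).

\begin{lem}\label{points}
Let $p_1,\dots,p_n$ be very general points of $\BP^2$. If an irreducible rational curve of degree $c$ has
multiplicity $m_i$ at $p_i$, then $\sum m_i<4c$.
\end{lem}

\begin{proof}
We may assume $m_1>0$. Consider the scheme parametrizing $n$ distinct points $p_i$, a morphism
$\varphi:\BP^1\to\BP^2$ of degree $c$, and effective divisors $Z_i\subset\varphi^{-1}(p_i)$ of degrees $m_i$.
By hypothesis, one of its reduced components dominates $(\BP^2)^n$. Take a general point of that component.
By generic smoothness, there is a first order deformation which fixes $p_2,\dots,p_n$ and moves $p_1$ with any
prescribed velocity $\dot p_1$. It defines a section $\dot\varphi$ of $\varphi^*T_{\BP^2}$, and
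$\dot\varphi\wedge d\varphi$ is a section of a line bundle of degree $3c-2$.

Near a point of $Z_i$, write $\varphi=p_i+\zeta g$ in affine coordinates, where $\zeta$ is an equation of $Z_i$. Then
\[
\dot\varphi=\dot p_i+\dot\zeta g+\zeta\dot g,\qquad d\varphi=g\,d\zeta+\zeta\,dg .
\]
So $\dot\varphi\wedge d\varphi$ vanishes on $Z_i$ for $i\ge2$. At a point of $Z_1$, the vector $g$ lies on the tangent
line of the corresponding branch. If we take $\dot p_1$ outside this line, then $\dot\varphi\wedge d\varphi$ is not
identically zero. Hence $\sum_{i\ge2}m_i\le3c-2$. Finally, $m_1\le c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $x,y,z$ be coordinates on $\A^3=\BP^3\setminus H$. Near $H$ we use the coordinates $x/z$, $y/z$ and $s=1/z$.
For each of the $36$ pairs $i=(\omega,\omega')$ of sixth roots of unity, consider the ideal
\[
I_i=(x/z-\omega-s^7,\ y/z-\omega',\ s^8),
\]
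which is supported at the point $p_i=(\omega:\omega':1)$ of $H$. For $t=(g_i)\in GL_3^{36}$ such that the points
$g_ip_i$ are distinct, let $W_t$ be the blowing-up of $\BP^3$ along the ideals $g_iI_i$. It is normal.
The proper transform $\wt H_t$ of $H$ is the blowing-up of $H$ at the points $g_ip_i$. Put $X_t=W_t\setminus\wt H_t$.

The threefold $X_t$ is smooth, and it is the disjoint union of $\A^3$ and $36$ affine planes. At $t_0=(1,\dots,1)$,
the $i$-th plane is given by $s=0$ in the chart with coordinates $(\xi,\eta,s)$, where
\[
x=\omega s^{-1}+s^6+\xi s^7,\qquad y=\omega's^{-1}+\eta s^7,\qquad z=s^{-1}.
\]
We can also obtain this plane by eight successive blowing-ups of points along the smooth curve defined by the first
two generators of $I_i$. Doing so for all $g_iI_i$, we get a smooth completion of $X_t$. Its boundary consists of the
proper transforms of $H$ and of the first seven exceptional divisors over each point. All centers move in sections,
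so these completions form a smooth family with a relative simple normal crossing boundary.

In the above chart,
\[
x^6-z^6=6\omega^5s+O(s^2),\qquad y^6-z^6=O(s^2).
\]
Thus $x^6-y^6$, $y^6-z^6$ and $x^6-z^6$ are regular on $X_{t_0}$ and vanish on all the added planes. For large $n$,
the locally nilpotent derivations
\[
(y^6-z^6)^n\frac{\partial}{\partial x},\qquad (x^6-z^6)^n\frac{\partial}{\partial y},\qquad
(x^6-y^6)^n\frac{\partial}{\partial z}
\]
of $\C[x,y,z]$ therefore preserve $\SO(X_{t_0})$. The intersection of their kernels is $\C$.

We next prove affineness. A complete curve in $X_{t_0}$ would meet both $\A^3$ and an added plane. On this curve,
the regular functions $x^6-z^6$ and $z(x^6-z^6)$ would have the constant values $0$ and $6\omega^5$, which is absurd.
So every curve in $W_{t_0}$ meets $\wt H_{t_0}$. Let $L_t$ be the pull-back of $8H$ minus the exceptional Cartier
divisor of $W_t\to\BP^3$. It is effective with support $\wt H_t$. Its restriction to $\wt H_t$ is
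$8\ell-\sum e_i$, where $\ell$ is the class of a line and the $e_i$ are the exceptional curves.

At $t_0$ the points $p_i$ form a complete intersection of two sextics. Hence $6\ell-\sum e_i$ is free of base points,
and $8\ell-\sum e_i$ is ample. By the Nakai--Moishezon criterion, $L_{t_0}$ is ample. It follows that $L_t$ is ample
for all $t$ in a Zariski neighborhood of $t_0$. Over this neighborhood the $X_t$ form a log deformation of affine
threefolds, and $\ML(X_{t_0})=\C$.

Now let $t$ be very general, and suppose that $X_t$ has a $G_a$-action. Let $G$ be the graded ring associated with
the order of pole along $\wt H_t$ on $\SO(X_t)$. Then $G_0=\C$, and Serre vanishing gives
$G_{8n}=H^0(\wt H_t,nL_t)$ for large $n$. By Lemma \ref{standard}, after replacing $f$ there by a power, we obtain
an effective divisor $\Delta\in|n(8\ell-\sum e_i)|$ with $n>0$ whose complement in $\wt H_t$ is a cylinder.
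The base of this cylinder is rational. Comparing with its completion $\BP^1\times\BP^1$, we see that every component
of $\Delta$ is a rational curve. The image of $\Delta$ in $H$ has degree $8n$ and multiplicity at least $n$ at each of
$36$ very general points. Lemma \ref{points}, applied to its components, gives $36n<32n$, a contradiction.

It remains to restrict the family to a line in the space of matrices joining $t_0$ to a very general point.
\end{proof}

All these threefolds contain $\A^3$, hence a cylinder. In dimension four the cylinders can disappear as well. The
mechanism is the well-known one of a conic bundle which has a rational section only for special parameters.

\begin{thm}\label{four}
There is a log deformation of affine fourfolds in which a dense set of fibers contain a cylinder and the very
general fiber does not.
\end{thm}

\begin{proof}
We use the notation of Section 1. Let $q'=q(v_1,v_2,v_3,0)$, and let $d_3$ be its determinant. Put
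\begin{gather*}
Z_t=\{(x_1,x_2,y)\mid y^2=d,\ \alpha\,d\,d_3\ne0\},\\
X_t=\{q'(v)=\alpha\}\subset Z_t\times\A^3 .
\end{gather*}
After shrinking $\Lambda$, the $X_t$ form a log deformation. Let $L=\C(Z_t)=K(\sqrt d)$. A nondegenerate quaternary
form is isotropic if and only if it is isotropic over its discriminant extension, and in that case it is hyperbolic
over this extension \cite[Chapter VII, Section 3]{Lam}. Hence $q'$ is isotropic over $L$ if and only if $t\in\Sigma$.

If $t\in\Sigma$, the generic fiber of $X_t\to Z_t$ has an equation $\xi\eta+\rho z^2=\alpha$. Its open set
$\xi\ne0$ yields a cylinder in $X_t$.

Conversely, a cylinder in $X_t$ gives an inclusion $\SO(X_t)\subset\Omega[s]$ with $\Omega(s)=\C(X_t)$. The surface
$Z_t$ is birational to a double plane branched along a smooth octic, so it is not uniruled. Therefore
$L\subset\Omega$, and $v$ is a nonconstant polynomial vector with $q'(v)=\alpha$. Its leading coefficient is an
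isotropic vector of $q'$ over $\C(X_t)$. But $\C(X_t)$ is purely transcendental over $L$, since the quadric
$q'=\alpha$ has the point $(1,0,0)$. So $q'$ is isotropic over $L$, and $t\in\Sigma$. Now apply Lemma \ref{HPT}.
\end{proof}

The following cases are not reached by our methods.

\begin{prob}
Let $N=3$, $4$ or $5$. If one fiber of a log deformation is $\A^N$, are the nearby fibers isomorphic to $\A^N$?
Is the existence of a cylinder invariant under log deformations of affine threefolds?
\end{prob}

\end{document}
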